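# Matching correlated block models below Otter's threshold in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study graph matching for correlated stochastic block models with $k$ known communities. We recover the matching when the squared edge correlation exceeds $\alpha_k\le 1/(\mathrm ek)$, the analogue of Otter's constant $\alpha_1\approx0.338$ for trees with $k$ vertex colours. The running time is $n^{o(1)}$ times the input size, for sparse and dense graphs alike. This is new even for Erdős–Rényi graphs, where the best previous bound was $n^{2+o(1)}$, at polylogarithmic degree. At logarithmic degree we reach the same threshold $\alpha_k$ without the community labels. This disproves a conjecture of Chai and Rácz.

## 1. Introduction

### 1.1 Model

The set $[n]$ is partitioned into communities $C_1,\dots,C_k$ of sizes $n_a\ge m$. For a pair $e$ of vertices, put $p_e=p$ if both lie in one community and $p_e=q$ otherwise. Set $q=0$ if $k=1$.

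A parent graph contains each pair $e$ independently with probability $p_e/s$. Graphs $A$ and $B$ each keep every parent edge independently with probability $s$. Thus the pairs $(A_e,B_e)$ are independent, with
$$\mathbb EA_e=\mathbb EB_e=p_e,\qquad \mathbb EA_eB_e=sp_e .$$
We observe $A$ and a copy of $B$ relabelled by an unknown permutation $\pi$, and we want to recover $\pi$. The parameters are known and may depend on $n$. Write
$$\bar p=\max(p,q),\qquad \rho=\frac{s-\bar p}{1-\bar p},\qquad \lambda=mp(1-p),$$
$$d_a=(n_a-1)p+(n-n_a)q,\qquad \mathcal E=n+\tfrac12\sum_a n_ad_a .$$
The correlation of $A_e$ and $B_e$ is $\rho_e=(s-p_e)/(1-p_e)\in[\rho,s]$. The quantity $\mathcal E$ is the expected size of each graph. Running time counts arithmetic operations, and "whp" means with probability $1-o(1)$.

Let $t_g=t_g(\kappa)$ be the number of isomorphism classes of rooted trees on $g$ vertices, each vertex carrying a colour from $[\kappa]$. Let $\alpha_\kappa$ be the radius of convergence of $\sum_g t_gx^g$. Cayley's formula and the Catalan bound give
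$$\frac{(\mathrm e\kappa)^g}{\mathrm e\,g^{3/2}}\le \frac{\kappa^g g^{g-1}}{g!}\le t_g\le(4\kappa)^g,\qquad\text{so}\qquad \frac1{4\kappa}\le\alpha_\kappa\le\frac1{\mathrm e\kappa}.\tag{1}$$
Here $\alpha_1\approx0.338$ is Otter's constant. Numerically, $\alpha_2\approx0.177$ and $\alpha_3\approx0.120$.

### 1.2 Previous results

Yang, Shin and Chung [1] recover $\pi$ when the labels are known and $s$ exceeds an unspecified constant close to $1$. With $m$ the smallest community size, they assume $q<p$ and
$$m=\Omega(n^{10/19}),\qquad (\log m)^{1.1}\le mp\le m^{1/20},\qquad mq\ge C(\log\log m)^2,$$
as well as $k\ge\max\{3,\,C\log\log m\cdot\log(mp)/\log m\}$. For equal sizes their running time is $O(km^4p)$.

The strongest other results we know are the following.

- **Erdős–Rényi graphs, all densities.** Mao, Wu, Xu and Yu [2] match in time $n^{C(\rho)}$ when $\rho^2>\alpha_1$. Their exponent diverges at the threshold.
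- **Erdős–Rényi graphs, running time.** Cheng, Wang and Ying [3] obtain time $n^{2+o(1)}$ for $s^2>\alpha_1$, provided the degree is at most polylogarithmic.
- **Erdős–Rényi graphs, polynomial degree.** Ding and Li [4] handle every constant correlation in polynomial time when the degree is $n^{\Omega(1)}$.
- **Two hidden communities, logarithmic degree.** Chai and Rácz [5] match in polynomial time when $s^2>\alpha_1$. They conjecture that no efficient algorithm exists when $s^2<\alpha_1$.
- **Detection.** Chen, Ding, Gong and Li [6] detect correlation between supercritical two-community models of constant degree when $s>\sqrt{\alpha_1}-\delta$, for a small $\delta>0$. They question the conjecture of [5] and leave matching open.

### 1.3 New results

**Theorem 1 (known labels).** Fix $\epsilon\in(0,1)$ and let $1\le\kappa\le k$. Assume:

- **(A)** $m\ge n^\epsilon$, $\lambda\to\infty$, $\bar p\le1-\epsilon$ and $q\le p/\epsilon$. If $\kappa\ge2$, also $mq\ge\epsilon$.
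- **(B)** Either $\kappa$ is fixed and $\rho^2\ge(1+\epsilon)\alpha_\kappa$, or $\log\kappa\le(\log\lambda)^{1/3}$ and $\rho^2\ge(1+\epsilon)/(\mathrm e\kappa)$.

There is a randomized algorithm that, given both graphs and their community labels, whp runs in time $n^{o(1)}\mathcal E$ and does the following.

1. It outputs a partial matching with no errors that covers a $1-o(1)$ fraction of every community.
2. If $s\,d_a\ge(1+\epsilon)\log n$ for all $a$, it outputs $\pi$.

**Theorem 2 (hidden labels).** Fix $k\ge2$, distinct constants $c_{\rm in},c_{\rm out}>0$, and $s\in(0,1]$ with $s^2>\alpha_k$. Let the labels be independent, uniform and unobserved, and let
$$p=sc_{\rm in}\frac{\log n}n,\qquad q=sc_{\rm out}\frac{\log n}n .$$
There is an algorithm that whp runs in time $n^{2+o(1)}$ and matches $n-o(n)$ vertices with no errors. If $s^2(c_{\rm in}+(k-1)c_{\rm out})/k>1$, it outputs $\pi$ whp.

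These theorems improve on earlier work in four ways.

- With $\kappa=3$, Theorem 1 covers the whole parameter range of [1] for every $s\ge0.36$, in almost linear time. It also removes the restriction $mp\le m^{1/20}$.
- If $k\to\infty$ and $mq\ge\epsilon$, every constant correlation suffices, and (B) gives an explicit range of vanishing correlations.
- With $k=1$, it reduces the running time of [3] from $n^{2+o(1)}$ to $n^{1+o(1)}$. It also applies beyond polylogarithmic degree.
- Since $\alpha_2\le1/(2\mathrm e)<\alpha_1$, Theorem 2 disproves the conjecture of [5].

The degree condition for exact recovery is information-theoretically sharp for $k=1$ [7], and for two balanced communities at logarithmic degree [8, 9].

We do not prove hardness below $\alpha_k$. For bounded $k$ and polynomial degree, [4] tolerates smaller constant correlations than we do, so our gain there is in running time. Our $o(1)$ exponents decay slowly, and we make no claim of practical speed.

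### 1.4 Method and credits

We use signed counts of rooted trees that begin with a long path. Both ingredients come from the chandeliers of [2]. The observation that known labels allow one to count coloured trees appears in [6].

A chandelier has $\Theta(\log n)$ edges, so counting it costs a polynomial factor. We instead use many scores, each built from trees with $o(\log n)$ edges, and require all of them to be large. Different scores must leave the root through different edges, in the spirit of the dangling-tree tests of [10, 3]. Our main estimate, Lemma 6, shows that for a false pair these scores behave as if they were independent, even in dense graphs.

This gives a pair test that costs $n^{o(1)}$ and has no false positives. We then search along common edges, which avoids testing all pairs.

In the analysis we take $\pi$ to be the identity and $n$ large.

## 2. The pair test

Sections 2–6 assume (A) and (B).

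### 2.1 Parameters and trees

By (B), the definition of $\alpha_\kappa$, and (1), there is a constant $g$ such that $t_g\rho^{2g}\ge\mathrm e$. Put $\Lambda=\log\lambda$, so that $\Lambda\to\infty$ and $\Lambda\le\log n$. Define
$$L=\lceil\Lambda^3\rceil,\qquad J=\lceil\Lambda^{-2}\log n+\Lambda^{1/2}\rceil,\qquad M=\lceil J\Lambda^{-1/2}\rceil,$$
$$N=M+gJ,\qquad \eta=\exp(-\Lambda^{1/2}/4).$$
Since $\rho^2\ge1/(4\kappa)$, we have
$$\kappa,\ L,\ \rho^{-1}\le \mathrm e^{O(\Lambda^{1/3})},\qquad N=O(J),\qquad J\Lambda^{1/3}=o(\log n),\qquad JL\ge\Lambda\log n.\tag{2}$$

Take a path $v_0v_1\cdots v_{M+J}$ rooted at $v_0$, and give $v_0,\dots,v_M$ colour $1$. For each $1\le j\le J$, identify $v_{M+j}$ with the root of one of the $t_g$ coloured rooted trees on $g$ vertices. Let $\mathcal T$ be the resulting family. Its members have $N$ edges and maximum degree at most $\Delta=g+1$.

For $1\le j<J$, the vertex $v_{M+j+1}$ is the only child of $v_{M+j}$ whose subtree has at least $g$ vertices. So the path can be recovered from the rooted tree, and different choices give non-isomorphic coloured rooted trees. Hence
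$$D:=|\mathcal T|=t_g^J\le(4\kappa)^N=n^{o(1)}.$$

### 2.2 Scores

Fix a community $V_1=C_a$, and let $V_2,\dots,V_\kappa$ be the next $\kappa-1$ communities in cyclic order. All estimates below are uniform in $a$. For pairs $e$ in $V_1\cup\dots\cup V_\kappa$, put
$$\sigma_e^2=p_e(1-p_e),\qquad x_e=\frac{A_e-p_e}{\sigma_e},\qquad y_e=\frac{B_e-p_e}{\sigma_e}.$$

An *embedding* of $T\in\mathcal T$ at $i\in V_1$ is an injective map $\phi$ with $\phi(v_0)=i$ and $\phi(v)\in V_{\mathrm{col}(v)}$ for all $v$. Its *image* is the corresponding subgraph of the complete graph. Write $x^\phi$ and $y^\phi$ for the products of $x_e$ and $y_e$ over the edges of the image.

Let $\mathrm{aut}(T)$ count the automorphisms that preserve root and colours, and set
$$z_T=\Big(\mathrm{aut}(T)\prod_{v\ne v_0}|V_{\mathrm{col}(v)}|\Big)^{-1/2}.$$
Let $\rho_T$ be the product of $\rho_e$ over an image of $T$; it depends only on $T$. Put $\mu=\sum_T\rho_T$. By (2) and $M\le2J\Lambda^{-1/2}$,
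$$\mu^2/D\ge D\rho^{2N}\ge \mathrm e^J\rho^{2M}\ge \mathrm e^{J/2}.\tag{3}$$

The algorithm makes two kinds of random choices, independently for the two graphs.

**Weights.** We use colour coding [11] with a balanced hash family [12]. Draw $H=\lceil\mathrm e^{N+1}\log^3n\rceil$ uniform maps $\chi$ from $V_1\cup\dots\cup V_\kappa$ to $[N+1]$. Each is injective on a given set of $N+1$ vertices with probability $P_N=(N+1)!/(N+1)^{N+1}\ge\mathrm e^{-N-1}$. Let $\gamma(\phi)$ be the number of these maps that are injective on the image of $\phi$, divided by $HP_N$. Define $\gamma'$ in the same way for $B$.

**Groups.** Draw uniform maps $f,f':V_1\to[L]$.

Chernoff bounds, with a union bound over at most $n^{N+1}$ vertex sets, show that with probability $1-n^{-\omega(1)}$,
$$\tfrac12\le\gamma,\gamma'\le\tfrac32,\qquad |\{u:f(u)=f'(u)=l\}|\ge0.9\,|V_1|/L^2\quad\text{for all } l.\tag{4}$$
In Sections 3–5 we fix choices satisfying (4).

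For $i,j\in V_1$ and $l\in[L]$, define the *features*
$$X_{i,l}(T)=z_T\sum_{\substack{\phi\text{ at }i\\ f(\phi(v_1))=l}}\gamma(\phi)x^\phi,\qquad Y_{j,l}(T)=z_T\sum_{\substack{\phi\text{ at }j\\ f'(\phi(v_1))=l}}\gamma'(\phi)y^\phi .$$
The scores are
$$\Phi_l(i,j)=\sum_{T\in\mathcal T}X_{i,l}(T)Y_{j,l}(T),\qquad \Psi(i,j)=\min_{l\in[L]}\frac{\Phi_l(i,j)}{\tau},\qquad\text{where }\tau=\frac{\mu}{20L^2}.$$
The test *accepts* $(i,j)$ if $\Psi(i,j)\ge1$.

**Proposition 3.** With probability $1-n^{-\omega(1)}$ the following hold.

- (a) All features for all communities can be computed in time $n^{o(1)}\mathcal E$. Each test then takes time $n^{o(1)}$.
- (b) $\Psi(i,j)<1/2$ for all distinct $i,j$ in the same community.
- (c) In every community $C_a$, all but at most $\eta n_a$ vertices $i$ have $\Psi(i,i)\ge2$.

*Proof of (a).* Fix $\chi$ and $T$. For $v\in T$, $u\in V_{\mathrm{col}(v)}$ and $I\subseteq[N+1]$, consider the embeddings $\phi$ of the subtree rooted at $v$ such that $\phi(v)=u$ and $\chi\circ\phi$ is a bijection onto $I$. Let $F_v(u,I)$ be the sum of $x^\phi$ over them. If $v$ has children $w_1,\dots,w_r$, then
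$$F_v(u,I)=\sum_{I=\{\chi(u)\}\sqcup I_1\sqcup\dots\sqcup I_r}\ \prod_{t=1}^r\ \sum_{u'\in V_{\mathrm{col}(w_t)}\setminus\{u\}}x_{uu'}F_{w_t}(u',I_t).$$

On each pair of communities, $x_{uu'}$ is a multiple of $A_{uu'}$ plus a constant. So the innermost sum can be computed for all $u$ in time linear in the size of $A[V_1\cup\dots\cup V_\kappa]$. There are $\mathrm e^{O(N)}$ choices of the sets, because $r\le\Delta$.

At the root, restrict to $f(u')=l$ and take $I=[N+1]$. Summing over $\chi$ and multiplying by $z_T/(HP_N)$ gives $X_{i,l}(T)$. The features of $B$ are computed in the same way.

Each vertex and edge is used for at most $\kappa$ values of $a$. Each graph has $O(\mathcal E)$ edges with probability $1-\mathrm e^{-\Omega(n)}$. So the total time is $\kappa DHL\mathrm e^{O(N)}\mathcal E=n^{o(1)}\mathcal E$. A test takes $O(DL)$ operations. ∎

Parts (b) and (c) are proved in Sections 4 and 5.

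## 3. Configurations

A *configuration* with roots $r_1,\dots,r_h\in V_1$ is a list $\mathcal C=(T_t,\phi_t)_{t\le h}$, where $\phi_t$ embeds the *shape* $T_t\in\mathcal T$ at $r_t$. Roots may repeat.

Let $R$ be the set of roots and $G$ the union of the images. Let $\nu_e$ be the number of images that contain the edge $e$. Call $\mathcal C$ *covered* if $\nu_e\ge2$ for every edge of $G$. Define
$$\xi=|E(G)|-|V(G)\setminus R|,\qquad b=\sum_{e\in E(G),\ e\subseteq V_1}(\nu_e-2),$$
$$\mathrm{wt}(\mathcal C)=\prod_tz_{T_t}\prod_{e\in E(G)}\sigma_e^{2-\nu_e}.$$
Every component of $G$ contains a root, so $\xi\ge0$.

**Lemma 4.** Let $Z_t\in\{x^{\phi_t},y^{\phi_t}\}$ for each $t$, and let $\mathcal P$ be a partition of $[h]$. Then $\prod_{P\in\mathcal P}\mathbb E\prod_{t\in P}Z_t$ is zero unless $\mathcal C$ is covered. Its absolute value is at most $\prod_e\sigma_e^{2-\nu_e}$.

*Proof.* The expression factors over edges, and an edge with $\nu_e=1$ contributes zero. If $\nu_e\ge2$, Hölder's inequality bounds the factor of $e$ by $\mathbb E|x_e|^{\nu_e}$, since $x_e$ and $y_e$ have the same law. This is at most $\sigma_e^{2-\nu_e}$, because $|x_e|\le1/\sigma_e$ and $\mathbb Ex_e^2=1$. ∎

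**Lemma 5.** Put $\Gamma=D\epsilon^{-N}(2+4L\Delta)^N$. For every list of $h\le4L$ roots,
$$\sum_{\mathcal C\text{ covered}}\mathrm{wt}(\mathcal C)\,m^{\xi/2}\lambda^{b/2}\le\Gamma^h.$$
Moreover, $\Gamma=n^{o(1)}$ and $\Gamma^4\lambda^{-M}\to0$.

*Proof.* The last two claims follow from (2), since $\Gamma=\exp(O(J\Lambda^{1/3}))$ and $\lambda^M\ge\exp(J\Lambda^{1/2})$.

The *pattern* of $\mathcal C$ records its shapes and which tree vertices have equal images. It determines $\xi$, $b$ and the weight.

*The total weight of one pattern.* For $u\in V(G)$, let $n(u)$ be the size of its community. Let $\nu_u$ count the non-root tree vertices mapped to $u$. Then $\sum_u\nu_u=\sum_e\nu_e=hN$, and covering implies $\nu_u\ge2$ for $u\notin R$.

A pattern has at most $\prod_{u\notin R}n(u)$ realizations, and $\prod_tz_{T_t}\le\prod_un(u)^{-\nu_u/2}$. In the product of these two bounds, every $n(u)$ has a nonpositive exponent, so we may replace it by $m$. The total weight of the pattern is therefore at most
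$$m^{|V(G)\setminus R|-hN/2}\prod_e\sigma_e^{2-\nu_e}=m^{-\xi}\prod_e(m\sigma_e^2)^{1-\nu_e/2}\le m^{-\xi}\lambda^{-b/2}\epsilon^{-hN}.\tag{5}$$
Here we used $m\sigma_e^2=\lambda$ inside $V_1$, and $m\sigma_e^2\ge\epsilon^2$ for every other edge that can occur.

*Counting patterns.* Choose the shapes in $D^h$ ways. Start with the vertices of $R$, and reveal the $hN$ non-root tree vertices in a fixed order, parents first. From the image of its parent, each such vertex does one of three things:

1. It follows a new edge to a new vertex, in one way.
2. It follows an existing edge, in at most $h\Delta$ ways.
3. It follows a new edge to an existing vertex, in at most $h(N+1)$ ways.

Exactly $\xi$ steps are of the third kind. Since $h(N+1)\le\sqrt m$,
$$\sum_{\text{patterns}}m^{-\xi/2}\le D^h\big(1+h\Delta+h(N+1)m^{-1/2}\big)^{hN}\le D^h(2+h\Delta)^{hN}.$$
Combining this with (5) proves the lemma. ∎

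## 4. False pairs

**Lemma 6.** For distinct $i,j\in V_1$,
$$\mathbb E\prod_{l=1}^L\Phi_l(i,j)^2\le(11D)^L .$$

*Proof.* Expand the product. Each term is a configuration made of $L$ *blocks*. Block $l$ has two $A$-trees rooted at $i$, of shapes $T,T'$, and two $B$-trees rooted at $j$, of the same two shapes. By Lemma 4 and (4), the expectation is at most $(3/2)^{4L}$ times the total weight of the covered configurations that occur.

The groups give the following property.

> (∗) A directed edge $(i,u)$ can be the first edge of a tree only in block $f(u)$. A directed edge $(j,u)$ can be the first edge of a tree only in block $f'(u)$.

Fix a covered configuration. For a component $Q$ of $G-\{i,j\}$, let $r_Q\ge1$ count the edges from $Q$ to $\{i,j\}$. Put
$$\xi_Q=|E(Q)|+r_Q-|V(Q)|\ge r_Q-1 .$$
Then $\xi=\sum_Q\xi_Q+\mathbf 1\{ij\in E(G)\}$. Call $Q$ *pendant* if $\xi_Q=0$. A pendant component has $r_Q=1$, and every other component has $r_Q\le2\xi_Q$.

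Call a block *isolated* if both of the following hold:

- Its two $A$-trees have the same image, and its two $B$-trees have the same image.
- Each of these two images, with its root deleted, is a pendant component met by no other tree.

**Claim.** At most $c_1\xi$ blocks are not isolated, where $c_1=8\Delta+10$.

Call a block *wild* if the first edge of one of its trees does not lead into a pendant component. At most $2\xi$ directed edges out of $i$ or $j$ fail to lead into a pendant component. By (∗), at most $2\xi$ blocks are wild.

The root of every shape has degree one. So any tree has at most $\Delta+1$ edges meeting $\{i,j\}$, and it meets at most $\Delta+1$ pendant components. The wild blocks therefore meet at most $8(\Delta+1)\xi$ pendant components. By (∗), at most that many blocks have a first edge leading into one of these components.

Consider any block not yet counted. Each of its trees enters a pendant component through the unique attaching edge, and so stays in that component. The component meets no wild block. Hence every tree that meets it has the attaching edge as its first edge. By (∗), only the two trees of this block with the relevant root can do so. Since the configuration is covered, both do, and they have the same image. So the block is isolated, which proves the claim.

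In an isolated block, equality of images forces $T=T'$, and every edge has multiplicity two. The total weight of all choices for one isolated block is thus at most
$$\sum_Tz_T^4\Big(\mathrm{aut}(T)\prod_{v\ne v_0}|V_{\mathrm{col}(v)}|\Big)^2=D.$$

Now suppose exactly $t$ blocks are not isolated. Deleting the isolated blocks leaves a covered configuration of $4t$ trees with the same value of $\xi$, and the weight factors accordingly. By the claim, $\xi\ge t/c_1$. Lemma 5 bounds the total weight by
$$\sum_{t=0}^L\binom LtD^{L-t}\,\Gamma^{4t}m^{-t/(2c_1)}=\big(D+\Gamma^4m^{-1/(2c_1)}\big)^L\le(2D)^L.$$
The last step uses $\Gamma=n^{o(1)}$ and $m\ge n^\epsilon$. Finally, $2(3/2)^4<11$. ∎

*Proof of Proposition 3(b).* If $\Psi(i,j)\ge1/2$, then $\prod_l\Phi_l(i,j)^2\ge(\tau/2)^{2L}$. Markov's inequality, (3) and (2) give
$$\mathbb P\big(\Psi(i,j)\ge\tfrac12\big)\le(44D/\tau^2)^L\le\big(O(L^4)\,\mathrm e^{-J/2}\big)^L\le\mathrm e^{-JL/4}\le n^{-\Lambda/4}.$$
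Take a union bound over all pairs. ∎

## 5. True pairs

**Lemma 7.** Uniformly in $i\in V_1$ and $l\in[L]$,
$$\mathbb E\Phi_l(i,i)\ge4\tau,\qquad \operatorname{Var}\Phi_l(i,i)=O\Big(\frac{\mu^2}{\lambda\rho^2}+D\Big).$$

*Proof.* **Mean.** For embeddings $\phi,\phi'$ of $T$ at $i$, the expectation $\mathbb Ex^\phi y^{\phi'}$ equals $\rho_T$ if the images coincide, and is zero otherwise. For each $\phi$ there are $\mathrm{aut}(T)$ embeddings $\phi'$ with the same image, and all of them agree with $\phi$ at $v_1$.

By (4) and $N^2=o(m)$, at least $(0.9-o(1))L^{-2}\prod_{v\ne v_0}|V_{\mathrm{col}(v)}|$ embeddings satisfy $f(\phi(v_1))=f'(\phi(v_1))=l$. So the mean is at least $(0.9-o(1))\mu/(4L^2)\ge4\tau$.

**Variance.** By (4), the variance is at most
$$(3/2)^4\sum_{T,T'}z_T^2z_{T'}^2\sum_{\phi_1,\dots,\phi_4}\big|\operatorname{Cov}(x^{\phi_1}y^{\phi_2},\,x^{\phi_3}y^{\phi_4})\big|,$$
where $\phi_1,\phi_2$ embed $T$ at $i$, and $\phi_3,\phi_4$ embed $T'$ at $i$. By Lemma 4, only covered configurations contribute, and each contributes $O(\mathrm{wt}(\mathcal C))$. By Lemma 5, those with $\xi\ge1$ contribute $O(\Gamma^4m^{-1/2})=o(1)$ in total.

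Suppose $\xi=0$. Then $G$ is a tree, and each embedding preserves distance from the root. Let $d\le M$ be the largest index such that all four embeddings agree on $v_0,\dots,v_d$. If $d=M$, then $b\ge2M$. By Lemma 5, these configurations contribute $O(\Gamma^4\lambda^{-M})=o(1)$.

Now let $d<M$. In every shape, $v_{d+1}$ is the only vertex at depth $d+1$. Covering therefore forces the four trees to split into two pairs at that depth. The pairs continue in disjoint subtrees of $G$, so covering also forces the two trees of each pair to have the same image.

Thus the first $d$ edges have multiplicity four, and all other edges have multiplicity two. For fixed $d$, shapes and pairing, the number of such configurations is at most $z_T^{-2}z_{T'}^{-2}|V_1|^{-d}$.

- *Pairing $\{1,2\},\{3,4\}$.* If $d=0$, the two images share no edge and the covariance is zero. If $d\ge1$, both the joint moment and the product of the means lie in $[0,\ \rho_T\rho_{T'}(p(1-p)\rho^2)^{-d}]$. The total contribution is $O(\mu^2)\sum_{d\ge1}(\lambda\rho^2)^{-d}=O(\mu^2/(\lambda\rho^2))$.
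- *The other two pairings.* These force $T=T'$. They contribute $O(D)\sum_{d\ge0}\lambda^{-d}=O(D)$. ∎

There may be polynomially many communities, so we also need concentration within each one.

**Lemma 8.** Let
$$S_l=\frac1{|V_1|}\sum_{i\in V_1}\big(\Phi_l(i,i)-\mathbb E\Phi_l(i,i)\big)^2 .$$
Then $S_l\le\mathbb ES_l+1$ with probability $1-n^{-\omega(1)}$.

*Proof.* The variable $S_l-\mathbb ES_l$ is a linear combination of variables $W-\mathbb EW$, where
$$W=(x^{\phi_1}y^{\phi_2}-\mathbb Ex^{\phi_1}y^{\phi_2})(x^{\phi_3}y^{\phi_4}-\mathbb Ex^{\phi_3}y^{\phi_4})$$
and the four embeddings have a common root.

Fix an integer $r\ge1$ and expand $\mathbb E(S_l-\mathbb ES_l)^{2r}$. Each term is a configuration of $2r$ such quadruples. Its expectation is a signed sum of $O_r(1)$ products of the kind in Lemma 4. So it vanishes unless the configuration is covered, and it has absolute value $O_r(1)\,|V_1|^{-2r}\mathrm{wt}(\mathcal C)$.

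By independence, the term also vanishes if some quadruple shares no edge with the others. In the remaining terms, $G$ has at most $r$ components. If there are $u$ distinct roots, this gives $\xi\ge u-r$.

There are $O_r(|V_1|^u)$ root lists with $u$ distinct roots. Lemma 5 now yields
$$\mathbb E(S_l-\mathbb ES_l)^{2r}\le O_r(\Gamma^{8r})\sum_{u=1}^{2r}|V_1|^{u-2r}m^{(r-u)/2}\le n^{o(1)}m^{-r/2}.$$
Apply Markov's inequality. Since $r$ is arbitrary and $m\ge n^\epsilon$, the lemma follows. ∎

*Proof of Proposition 3(c).* By (2) and (3), both $1/(\lambda\rho^2)$ and $D/\mu^2$ are at most $\eta^2$. Lemmas 7 and 8 then give $S_l/\tau^2=O(L^4\eta^2)$, for all $l$ and all communities, with probability $1-n^{-\omega(1)}$.

If $\Psi(i,i)<2$, then some $\Phi_l(i,i)$ is more than $2\tau$ below its mean. The fraction of such $i$ is at most $\sum_lS_l/(4\tau^2)=O(L^5\eta^2)\le\eta$. ∎

## 6. Proof of Theorem 1

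### 6.1 Almost exact matching

Treat each community $C_a$ separately, as follows.

1. Form $A^*$ by keeping each edge of $A[C_a]$ independently with probability $\eta^{-4}/(n_ap)$. This is at most $1$, because $\eta^{-4}\le\lambda$.
2. Choose $\lceil\log n\rceil$ independent uniform vertices of $A[C_a]$. Test each against every vertex of $B[C_a]$.
3. Whenever a pair $(w,w')$ is accepted for the first time, match it. Then test all pairs in $N_{A^*}(w)\times(N_B(w')\cap C_a)$.

By Proposition 3(b), no false pair is matched.

**Time.** Whp all degrees in $A^*$ are at most $2\eta^{-4}+\log^2n=n^{o(1)}$. The total number of tests is then at most
$$n\lceil\log n\rceil+n^{o(1)}\sum_w\deg_B(w)=n^{o(1)}\mathcal E .$$

**Coverage.** The graph $A^*\cap B$ on $C_a$ is an Erdős–Rényi graph with edge probability $s\eta^{-4}/n_a$. By (2), $s\eta^{-2}\to\infty$. So, except with probability
$$4^{n_a}\exp(-s\eta^{-2}n_a)=n^{-\omega(1)},$$
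any two disjoint sets of size at least $\eta n_a$ are joined by an edge of this graph.

Let $\mathcal G=\{i\in C_a:\Psi(i,i)\ge1\}$. By Proposition 3(c), $|\mathcal G|\ge(1-\eta)n_a$. Some component of $(A^*\cap B)[\mathcal G]$ has at least $\eta n_a$ vertices. Otherwise some union of components would have size in $[\eta n_a,2\eta n_a)$, and it would have no edge to the rest of $\mathcal G$.

Fewer than $\eta n_a$ vertices of $\mathcal G$ can lie outside this component, so its size is at least $(1-2\eta)n_a$. Step 2 misses it with probability at most $(2\eta)^{\log n}=n^{-\omega(1)}$. If step 2 hits it, step 3 matches all of it.

Thus whp at most $2\eta n_a$ vertices remain unmatched in every $C_a$. This proves part 1.

### 6.2 Exact matching

Assume $sd_a\ge(1+\epsilon)\log n$ for all $a$. We use percolation matching [13, 2], with subsampling to control the running time.

Put $\ell=\rho^{-2}\log^2n=n^{o(1)}$ and $\ell_a=\min(d_a,\ell)$. Each $u\in C_a$ keeps each of its $A$-neighbours independently with probability $\ell_a/d_a$. Call the resulting set $N^*(u)$. For $u,v\in C_a$, let
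$$K(u,v)=|N^*(u)\cap N_B(v)| .$$
This is a sum of independent indicators. Its mean is $s\ell_a$ if $u=v$, and at most $\bar p\ell_a$ otherwise.

**Thresholds.** We choose numbers $\theta_a$ and $\psi_a$ with $\psi_a\ge c\max(\log n,\rho\ell_a)$, for a constant $c>0$, such that whp
$$K(u,v)<\theta_a,\qquad K(u,u)\ge\theta_a+\psi_a\qquad\text{for all $a$ and all distinct }u,v\in C_a.\tag{6}$$

*Case $d_a\ge\ell$.* Take $\theta_a=(s+\bar p)\ell/2$ and $\psi_a=(s-\bar p)\ell/4$. We have $s-\bar p\ge\epsilon\rho$. By Bernstein's inequality, each inequality in (6) fails with probability at most $\exp(-\Omega(\rho^2\ell))=n^{-\omega(1)}$.

*Case $d_a<\ell$.* Here $\bar p\ell_a\le\ell^2/(\epsilon(m-1))\le n^{-\epsilon/2}$. Take $\theta_a=\lceil6/\epsilon\rceil$. For $u\ne v$,
$$\mathbb P(K(u,v)\ge\theta_a)\le(\bar p\ell_a)^{\theta_a}\le n^{-3}.$$
For a small enough constant $\beta>0$, the Chernoff bound gives
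$$\mathbb P\big(K(u,u)\le\beta sd_a\big)\le\exp\big(-sd_a(1-\beta\log(\mathrm e/\beta))\big)\le n^{-1-\epsilon/2}.$$
Take $\psi_a=\beta sd_a/2$, which exceeds $\theta_a$. A union bound over both cases proves (6).

**Algorithm.** Start from the matching $\hat\pi$ of Section 6.1. For $u,v\in C_a$, maintain the number of matched $w\in N^*(u)$ with $\hat\pi(w)\in N_B(v)$. Whenever $u$ is unmatched and this counter is at least $\theta_a$, match $u$ to $v$. By (6) and induction, no error is made.

**Every vertex is matched.** Suppose the process stops with a nonempty unmatched set $U$. Then $|U\cap C_a|\le2\eta n_a$ for all $a$. By (6), each $u\in U\cap C_a$ has $|N^*(u)\cap U|\ge\psi_a$. Therefore
$$Z_U:=\sum_a\sum_{u\in U\cap C_a}\frac{|N^*(u)\cap U|}{\psi_a}\ge|U|.$$

Now fix any nonempty $U$ satisfying these size bounds. For $u\in C_a$ we have $\mathbb E|N^*(u)\cap U|\le4\eta\ell_a$. Hence $\mathbb EZ_U\le4\eta|U|/(c\rho)$, and $\eta/\rho\to0$ by (2).

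Grouped by unordered pairs of vertices, $Z_U$ is a sum of independent variables in $[0,2/(c\log n)]$. The Chernoff bound gives
$$\mathbb P(Z_U\ge|U|)\le\Big(\frac{4\mathrm e\eta}{c\rho}\Big)^{c|U|\log n/2}\le n^{-2|U|}.$$
These probabilities sum to $o(1)$ over all nonempty $U$. So whp the process matches every vertex.

**Time.** Store only the nonzero counters. Each increment corresponds to a triple $(u,w,v)$ with $u,v$ in one community, $w\in N^*(u)$ and $v\in N_B(w)$. Whp, for all $u,w,a$,
$$|N^*(u)|\le2\ell,\qquad |N_B(w)\cap C_a|\le2n_a\bar p+\log^2n .$$
Since $\bar p\le p/\epsilon$, the number of increments is at most $2\ell\sum_an_a(2n_a\bar p+\log^2n)=n^{o(1)}\mathcal E$. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

Whp every community has size $(1+o(1))n/k$. Take $\kappa=k$ and $m=\lfloor n/(2k)\rfloor$. Then (A) and (B) hold for some $\epsilon>0$. Here $\Lambda\sim\log\log n$, so
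$$N=O\big(\log n/(\log\log n)^2\big)\qquad\text{and}\qquad(\log n)^N=n^{o(1)}.\tag{7}$$

We use one external result, specialized to our model.

> **Yun–Proutière [14, Theorem 2].** Fix $0<\delta<\min\{1,\ s(\sqrt{c_{\rm in}}-\sqrt{c_{\rm out}})^2/k\}$. There is an algorithm running in time $n\,\mathrm{polylog}(n)$ that, given one of the two graphs, whp misclassifies at most $n^{1-\delta}$ vertices, up to a renaming of the communities.

Apply it to each graph. For each of the $(k!)^2$ ways to name the estimated communities, do one *run*:

1. Compute the features using the estimated labels.
2. Test all pairs with equal estimated labels.
3. Take a maximal matching among the accepted pairs.

All runs use the same groups and hash maps, drawn on all of $[n]$. The total time is $n^{2+o(1)}$.

### 7.1 One run is almost correct

Consider a run in which at most $n^{1-\delta}$ labels are wrong in each graph. We compare its features with the *ideal* features, computed from the true labels. Proposition 3 applies to the ideal features. The comparison is deterministic, so it allows the label errors to depend on the graphs.

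Let $F$ be the set of mislabelled vertices of $A$. Put $W_{uw}=C(A_{uw}+\bar p)/\sqrt{\log n}$ for a large constant $C$. Under either labelling, the term of $X_{i,l}(T)$ indexed by $\phi$ has absolute value at most
$$\tfrac32\prod_{vv'\in E(T)}W_{\phi(v)\phi(v')}.\tag{8}$$

Whp all degrees are $O(\log n)$, so the symmetric matrix $W$ has row sums at most $\log n$. Fix the image of any one tree vertex and sum (8) over the images of the others. By (7), the result is at most $\frac32(\log n)^N=n^{o(1)}$. This has two consequences:

- Every feature has absolute value at most $n^{o(1)}$.
- The terms whose image meets $F$ have total absolute value at most $n^{1-\delta+o(1)}$, summed over all $i,l,T$.

A term whose image avoids $F$ changes only through $z_T$, by a factor $1+O(Nn^{-\delta})$. So outside a set of $n^{1-\delta/2+o(1)}$ *disturbed* vertices, which we take to include $F$, every feature is within $n^{-\delta/2+o(1)}$ of its ideal value. The same holds for $B$.

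We have $D=n^{o(1)}$, and $\tau\ge1$ by (3). So $\Psi$ changes by $o(1)$ on every tested pair of undisturbed vertices. By Proposition 3(b), each accepted false pair has a disturbed endpoint. The matching of this run therefore has $o(n)$ false pairs. By Proposition 3(c) and maximality, it has $n-o(n)$ true pairs.

### 7.2 Removing errors

We use the core idea of Cullina, Kiyavash, Mittal and Poor [15]. The *overlap graph* of a partial matching $\hat\pi$ joins matched vertices $u,w$ when $A_{uw}=B_{\hat\pi(u)\hat\pi(w)}=1$.

**Lemma 9.** Fix $\zeta>0$. There is a constant $\zeta'>0$ such that whp:

1. $|N_A(u)\cap N_B(v)|\le2$ for all $u\ne v$.
2. Every nonempty set $U$ with $|U|\le\zeta'n$ spans fewer than $\zeta|U|\log n$ edges of $A$.
3. Every partial matching whose overlap graph has minimum degree at least $27$ has no errors.

*Proof.* Part 1 fails with probability at most $n^2(n\bar p^2)^3=o(1)$.

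For part 2, a fixed set $U$ spans $O(\zeta'|U|\log n)$ edges in expectation. For small $\zeta'$, the Chernoff bound gives failure probability at most $(O(\zeta'/\zeta))^{\zeta|U|\log n}\le n^{-2|U|}$. Sum over $U$.

For part 3, suppose such a matching $\hat\pi$ has $t\ge1$ wrongly matched vertices. By part 1, each has at most two correctly matched neighbours in the overlap graph. So these $t$ vertices span at least $25t/2$ overlap edges.

At most $t/2$ of these edges satisfy $\hat\pi(e)=e$, since $\hat\pi$ must swap the ends of such an edge. At least $12t$ edges remain. Each remaining edge $e$ conflicts with at most two others, namely $\hat\pi(e)$ and $\hat\pi^{-1}(e)$. So we can select $4t$ of them such that the $8t$ pairs $e,\hat\pi(e)$ are all distinct.

For fixed choices, the corresponding $8t$ edge indicators are independent. A union bound over the wrong vertices, their images and the selected edges gives
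$$\sum_{t\ge1}n^{2t}\binom{t^2}{4t}\bar p^{\,8t}\le\sum_{t\ge1}\big(n^2(n\bar p^2)^4\big)^t=o(1).\qquad∎$$

The expected degrees in $A\cap B$ are $(1+o(1))\,s^2(c_{\rm in}+(k-1)c_{\rm out})k^{-1}\log n$. By Chernoff's and Markov's inequalities, there is a constant $\zeta>0$ such that whp all but $o(n)$ vertices have degree at least $3\zeta\log n$ in $A\cap B$. Under the exact recovery condition, $\zeta$ can be chosen so that all vertices do, as in Section 6.2. Apply Lemma 9 with this $\zeta$.

Restrict the matching of each run to the $27$-core of its overlap graph, and keep the largest result. By Lemma 9(3), it has no errors.

To bound its size, consider the run of Section 7.1. Let $U_0$ consist of the vertices that are not correctly matched or have degree below $3\zeta\log n$ in $A\cap B$. Then $|U_0|=o(n)$, and $(A\cap B)-U_0$ is a subgraph of the overlap graph.

Repeatedly delete vertices of degree below $27$ from this subgraph. Each deleted vertex has at least $2\zeta\log n$ neighbours among $U_0$ and the earlier deleted vertices. After $|U_0|+1$ deletions, a set of size $2|U_0|+1$ would span at least $2\zeta(|U_0|+1)\log n$ edges. This contradicts Lemma 9(2). So the core has $n-o(n)$ vertices, which proves the first assertion.

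For exact recovery, repeatedly match an unmatched vertex $u$ to $v$ whenever they have three common matched neighbours. By Lemma 9(1), this makes no errors. Suppose it stops with a nonempty unmatched set $U$. Then $|U|=o(n)$, and every vertex of $U$ has at least $3\zeta\log n-2$ neighbours in $U$. This again contradicts Lemma 9(2).

Pruning and completion take time $n\,\mathrm{polylog}(n)$. This proves Theorem 2. ∎

## References

1. J. Yang, D. Shin, H. W. Chung. Efficient algorithms for exact graph matching on correlated stochastic block models with constant correlation. ICML 2023; arXiv:2305.19666.
2. C. Mao, Y. Wu, J. Xu, S. H. Yu. Random graph matching at Otter's threshold via counting chandeliers. STOC 2023; arXiv:2209.12313.
3. J. Cheng, Z. Wang, L. Ying. Near-quadratic error-free graph matching above Otter's threshold via approximate local tree correlation testing. arXiv:2611.02281, 2026.
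4. J. Ding, Z. Li. A polynomial-time iterative algorithm for random graph matching with nonvanishing correlation. *Mathematics of Operations Research*, 2026.
5. S. Chai, M. Z. Rácz. Efficient graph matching for correlated stochastic block models. NeurIPS 2024; arXiv:2412.02661.
6. G. Chen, J. Ding, S. Gong, Z. Li. Detecting correlation efficiently in stochastic block models: breaking Otter's threshold in the entire supercritical regime. arXiv:2503.06464.
7. Y. Wu, J. Xu, S. H. Yu. Settling the sharp reconstruction thresholds of random graph matching. *IEEE Transactions on Information Theory*, 2022.
8. D. Cullina, K. Singhal, N. Kiyavash, P. Mittal. On the simultaneous preservation of privacy and community structure in anonymized networks. Preprint, 2016.
9. M. Z. Rácz, A. Sridhar. Correlated stochastic block models: exact graph matching with applications to recovering communities. NeurIPS 2021; arXiv:2107.06767.
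10. L. Ganassali, L. Massoulié, M. Lelarge. Correlation detection in trees for planted graph alignment. arXiv:2107.07623.
11. N. Alon, R. Yuster, U. Zwick. Color-coding. *Journal of the ACM*, 1995.
12. N. Alon, S. Gutner. Balanced families of perfect hash functions and their applications. *ACM Transactions on Algorithms*, 2010.
13. L. Yartseva, M. Grossglauser. On the performance of percolation graph matching. COSN 2013.
14. S.-Y. Yun, A. Proutière. Optimal cluster recovery in the labeled stochastic block model. NeurIPS 2016; arXiv:1510.05956.
15. D. Cullina, N. Kiyavash, P. Mittal, H. V. Poor. Partial recovery of Erdős–Rényi graph alignment via $k$-core alignment. *Proceedings of the ACM on Measurement and Analysis of Computing Systems*, 2019.
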